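\documentclass[10pt]{llncs}

\usepackage{amsmath,amssymb}

\newcommand{\head}{\mathrm{head}}
\newcommand{\tail}{\mathrm{tail}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Max-Flow Oracles for Sparse Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
We study the \emph{max-flow oracle} problem: store a directed graph so that
the maximum number of edge-disjoint paths between two given vertices can be found quickly.
For every fixed $\varepsilon>0$ we give a $(1+\varepsilon)$-approximate oracle for graphs with $m$ edges
that takes $O(m^{2-\gamma})$ space and $O(m^{1-\gamma})$ worst case query time, where $\gamma=\Omega(\varepsilon)$.
On sparse graphs it is polynomially smaller than the table of all answers
and polynomially faster than computing a flow.
The answer is exact whenever the flow value is below $1/\varepsilon$.
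As a result we also get exact \emph{edge connectivity} and \emph{vertex connectivity} oracles,
with truly subquadratic space and truly sublinear query time, for directed graphs of bounded degree.
\end{abstract}

\section{Introduction and Related Work}
The number $\lambda(s,t)$ of edge-disjoint paths from $s$ to $t$ is the value of a maximum flow with unit capacities.
It is also the number of links that must fail before $s$ loses contact with $t$.
When many pairs of one network are queried, it is natural to preprocess the network.
For undirected graphs this is well understood.
The tree of Gomory and Hu \cite{GH61} holds the values of all pairs of the $n$ vertices in $O(n)$ space
and supports fast queries; see also \cite{AKT20}.
Pettie et al. \cite{PSY22} studied the space needed for undirected vertex connectivity.
Directed graphs have no such tree \cite{Ben95}.

Work on general directed graphs has concentrated on computing the table of all $n^2$ answers.
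Cheung et al. \cite{CLL13} compute it in $O(m^{\omega})$ time, where $\omega$ is the matrix multiplication exponent.
Georgiadis et al. \cite{GGIPU17} decide for all pairs whether $\lambda(s,t)\ge 2$.
Abboud et al. \cite{Abb19} treat larger bounds in acyclic graphs,
and Akmal and Jin \cite{AJ23} compute all the values $\min(\lambda(s,t),c)$ in $\tilde O((cn)^{\omega})$ time.
Without a table, a query takes $m^{1+o(1)}$ time by the algorithm of Chen et al. \cite{CKLPPS22}.

We know of no earlier oracle for general sparse directed graphs that improves polynomially on both extremes,
even for approximate answers or for the test $\lambda(s,t)\ge2$.
There was also a reason to doubt that one exists.
Any such oracle decides reachability, and Goldstein et al. \cite{GKLP17}, following P\u{a}tra\c{s}cu \cite{Pat11},
hypothesized that reachability needs nearly quadratic space or linear query time.

In this paper we show that such an oracle does exist.
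For every fixed integer $g\ge1$ we give a structure of size $O(m^{2-\gamma})$, with $\gamma=\Omega(1/g)$,
that returns in $O(m^{1-\gamma})$ time an integer between
\[
\lambda(s,t)\qquad\text{and}\qquad \lambda(s,t)+\lfloor \lambda(s,t)/g\rfloor .
\]
The graph may have cycles and arbitrary degrees.
The preprocessing takes expected polynomial time.
Queries are deterministic, and the bounds hold for every pair.
The constant hidden in $\gamma$ is extremely small, and we do not try to improve it.

We rely on several earlier ideas.
One is the data structure of Alman and Vassilevska Williams \cite{AVW26} for the entries of a thin matrix product.
Two others are the cut covering theorem of Kratsch and Wahlstr\"om \cite{KW20}
and the expression of connectivity as a rank, as in \cite{CLL13}.
Goldberg and Harrelson \cite{GH05} used landmarks to prune shortest path searches.
Our argument that a few stored cuts leave little to explore is related to those of
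Clarkson \cite{Cla95} and of Larsen and Williams \cite{LW17}.
Forster et al. \cite{FNSYY20} ended a local search for a cut at a random edge.
From Cohen and Porat \cite{CP10} we take the tabulation of large objects
and the search for a common element of two sets through a binary tree of emptiness tests.

Section~\ref{sec:problem} defines the problem and Sect.~\ref{sec:solution} gives the oracle.
The oracle uses an auxiliary query, which is solved in Sect.~\ref{sec:boundary}.
Section~\ref{sec:related} derives the exact and vertex connectivity oracles,
and Sect.~\ref{sec:conclusions} lists what remains open.

\section{Max-Flow Oracle Problem}\label{sec:problem}
\begin{definition}
Let $G=(V,E)$ be a directed graph with $n$ vertices and $m$ edges, and let $g\ge1$ be a fixed integer.
The \emph{max-flow oracle} problem is to preprocess $G$ so that, given $s\ne t$,
we can return an integer in $[\lambda,\lambda+\lfloor\lambda/g\rfloor]$, where $\lambda=\lambda(s,t)$.
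\end{definition}

Parallel edges are allowed.
We assume that there are no loops and no isolated vertices, so $n\le 2m$.
We work in the word RAM with $\Theta(\log m)$-bit words and count space in words.
Constant factors may depend on $g$, and $\tilde O$ hides powers of $\log m$.

The two naive solutions are to keep all answers, in $O(n^2)$ space, and to keep only $G$ and compute a flow for each query.
For dense graphs the first is essentially optimal.
If all edges go from one half of $V$ to the other, the answers determine the graph, so $\Omega(n^2)$ bits are needed.
The question is therefore about sparse graphs.

For $X\subseteq V$ let $\partial X$ be the set of edges entering $X$, and let $\delta(X)=|\partial X|$.
An \emph{$(s,t)$-cut} is a set $X$ with $t\in X\subseteq V\setminus\{s\}$.
By Menger's theorem $\lambda(s,t)$ is the least $\delta(X)$ of such a set.
The function $\delta$ is submodular, so the minimum $(s,t)$-cuts are closed under union and intersection.
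We denote the smallest of them by $T(s,t)$, and we put $T(s,s)=\emptyset$.

\begin{lemma}\label{lem:uncross}
Let $s\neq t$, $T=T(s,t)$ and $X\subseteq V\setminus\{s\}$.
Then $\delta(X\cap T)\le\delta(X)$.
If equality holds, then $X\cup T$ is a minimum $(s,t)$-cut.
\end{lemma}
\begin{proof}
We have $\delta(X\cap T)+\delta(X\cup T)\le\delta(X)+\delta(T)$.
Also $\delta(X\cup T)\ge\delta(T)$, because $X\cup T$ is an $(s,t)$-cut.
\qed
\end{proof}

\section{Max-Flow Oracle Solution}\label{sec:solution}
For each source we store the edges of its minimum cuts to a few landmarks,
and a small network that summarizes the paths between these edges.
A query joins this network to a small part of $G$ and computes a flow.
The flow may be too large, because the summary and the explicit part may use the same edge of $G$.
We remove most of this double counting in $g$ stages.

We use the parameters
\[
k=\lceil m^{\gamma}\rceil,\qquad r=k^{110g},\qquad \gamma=c_0/g .
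\]
Every term written as $r^{O(1)}$ below has an absolute constant in its exponent.
We choose the absolute constant $c_0>0$ so that all these terms are $O(m^{1/4})$.
We may assume that $m$ is large enough to have $k\ge\max(17,3g)$.

\subsection{Preprocessing}
A source is \emph{small} if its out-degree is at most $k$, and a target is \emph{small} if its in-degree is at most $k$.
A pair $(s,t)$ is small if both are.
At most $m/k$ sources and $m/k$ targets are not small.
We store $\lambda(s,t)$ for all pairs that are not small, and from now on consider only small pairs.

We will choose a set $\Lambda$ of at most $r$ small targets, called \emph{landmarks}.
The same landmarks serve all sources.
The next notions depend on the source $s$, which we omit from the notation.

\begin{definition}
The \emph{landmark cuts} are the sets $T(s,\ell)$ for $\ell\in\Lambda$.
A \emph{gate} is an edge that leaves $s$ or enters a landmark cut, and $\Gamma$ is the set of gates.
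The graph $G^\circ$ is $G$ without the gates and the edges entering $s$.
The \emph{cell} $J(v)$ of a vertex $v\ne s$ is the intersection of $V\setminus\{s\}$ with all landmark cuts that contain $v$.
\end{definition}

Since $s$ is small, $|\Gamma|\le k(r+1)$.

\begin{lemma}\label{lem:cells}
For every $v\ne s$:
\begin{enumerate}
\item[(a)] $\partial J(v)\subseteq\Gamma$ and $\delta(J(v))\le k$.
\item[(b)] If $u\in J(v)$ then $J(u)\subseteq J(v)$.
\item[(c)] If $u$ reaches $v$ in $G^\circ$ then $u\in J(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
An edge entering an intersection of sets enters one of them.
The bound in (a) follows from $\delta(V\setminus\{s\})\le k$ and Lemma~\ref{lem:uncross}.
For (b), every landmark cut that contains $v$ also contains $u$.
For (c), no edge of $G^\circ$ enters $J(v)$.
\qed
\end{proof}

\begin{definition}
A vertex $v$ is \emph{bad} for $(s,t)$ if $v\in T(s,t)$ and
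\[
\delta(J(v)\cap T(s,t))<\delta(J(v)).
\]
A small pair is \emph{typical} if at most $k^2m/r$ edges have a bad head and at most $2k^3$ gates have a bad tail.
\end{definition}

\begin{lemma}\label{lem:star}
For $s\ne t$ there is a minimum $(s,t)$-cut $T^*$ such that $J(v)\subseteq T^*$ for every $v\in T^*$ that is not bad.
\end{lemma}
\begin{proof}
Let $T=T(s,t)$.
If $u\in T$ is not bad, then $T\cup J(u)$ is a minimum cut by Lemma~\ref{lem:uncross}.
Let $T^*$ be the union of $T$ and all these cuts.
It is a minimum cut, and the claim holds for $v\in T$.
Any other $v\in T^*$ lies in one of these cells $J(u)$, and then $J(v)\subseteq J(u)\subseteq T^*$.
\qed
\end{proof}

To choose the landmarks, draw small targets $\ell_1,\ldots,\ell_r$ and an index $i\in\{0,\ldots,r-1\}$,
all uniformly and independently.
Take $\Lambda=\{\ell_1,\ldots,\ell_i\}$.

\begin{lemma}\label{lem:typical}
The expected number of small pairs that are not typical is at most $2n^2/k$.
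\end{lemma}
\begin{proof}
Fix $s$, and add $\ell_1,\ldots,\ell_r$ as landmarks one at a time.
For each $v$, the number $\delta(J(v))$ starts at $k$ or less and never increases.
It decreases whenever $v$ is bad for $(s,\ell_{j+1})$ with respect to the first $j$ landmarks.
Hence each vertex is bad in at most $k$ of the $r$ steps.
Summed over the steps, there are at most $km$ edges with a bad head
and at most $k\cdot k(r+1)\le 2k^2r$ gates with a bad tail.

Given $\Lambda$, the vertex $\ell_{i+1}$ is a uniform small target.
So for a uniform small target $t$ the two counts have expectations at most $km/r$ and $2k^2$.
By Markov's inequality, each exceeds $k$ times its bound with probability at most $1/k$.
Now sum over $s$.
\qed
\end{proof}

Next we summarize the paths of $G^\circ$ between gates.
We use the following theorem, in which vertex cuts may contain terminals.

\begin{lemma}[Kratsch and Wahlstr\"om \cite{KW20}]\label{lem:kw}
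Let $S_1,S_2$ be sets of nodes of a directed graph.
There is a set of $O(|S_1||S_2|\min(|S_1|,|S_2|))$ nodes that contains a minimum $(A_1,A_2)$-vertex cut
for all $A_1\subseteq S_1$ and $A_2\subseteq S_2$.
It can be found in randomized polynomial time, with failure probability exponentially small in the number of nodes.
\end{lemma}

Build a graph $\hat G$ with a node for each edge of $G^\circ$ and two nodes $b^-,b^+$ for each gate $b$.
There is an arc from an edge $e$ of $G^\circ$, or from a node $e^+$,
to an edge $e'$ of $G^\circ$, or to a node $e'^-$, whenever $\head(e)=\tail(e')$.
Thus a path from $b^+$ to $b'^-$ is a trail in $G^\circ$, possibly empty, from $\head(b)$ to $\tail(b')$.
We add $m$ isolated nodes to make the failure probability negligible,
and apply Lemma~\ref{lem:kw} with $S_1=\{b^+:b\in\Gamma\}$ and $S_2=\{b^-:b\in\Gamma\}$.
Let $Z$ consist of the edges of $G^\circ$ in the resulting set.

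The \emph{skeleton} of $s$ has the nodes $Z\cup S_1\cup S_2$.
It has an arc from $x$ to $y$ if $\hat G$ has a path from $x$ to $y$ with no interior node in $Z$.
Its size is $r^{O(1)}$.

\begin{lemma}\label{lem:skeleton}
(a) A path in $G^\circ$ from $\head(b)$ to $\tail(b')$ gives a skeleton path from $b^+$ to $b'^-$
whose interior nodes are edges of the given path.

(b) Suppose that the skeleton has $q$ node-disjoint paths from $A_1\subseteq S_1$ to $A_2\subseteq S_2$.
Then $G^\circ$ has $q$ edge-disjoint trails, each from the head of a gate of $A_1$ to the tail of a gate of $A_2$.
\end{lemma}
\begin{proof}
For (a), keep those edges of the path that are in $Z$.
For (b), take a minimum $(A_1,A_2)$-vertex cut of $\hat G$ that consists of skeleton nodes.
Each skeleton path expands to a walk in $\hat G$ that meets no further skeleton node,
since nodes of $S_1\cup S_2$ cannot be interior to a path.
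So each of the $q$ paths meets the cut, and the cut has at least $q$ nodes.
Apply Menger's theorem in $\hat G$.
\qed
\end{proof}

We cannot afford to store $\partial J(v)$ for every $s$ and $v$.
In Sect.~\ref{sec:boundary} we prove the following.

\begin{lemma}\label{lem:boundary}
A structure of size $O(m^2/k)$ can be built in polynomial time so that, with high probability,
it returns $\partial J(v)$ in $\tilde O(k^{2.5}\sqrt r)$ time for every small source $s$ and every $v\ne s$.
\end{lemma}

We store this structure and the lists of incoming edges of $G$.
For each small source we store its skeleton, its gates in a dictionary,
and a table that tells for two gates $y,b$ whether $\head(y)\in J(\tail(b))$.
A list of exceptional pairs will be added at the end.

\begin{theorem}\label{thm:space}
The structures described so far take $O(m^2/k)$ space.
\end{theorem}
\begin{proof}
The pairs that are not small take $O(nm/k)$ space.
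The data of all small sources take $n\cdot r^{O(1)}=O(m^{5/4})$ space.
The rest is $G$ and the structure of Lemma~\ref{lem:boundary}.
\qed
\end{proof}

\subsection{Query Answering}
Fix a small pair $(s,t)$ and let $\lambda=\lambda(s,t)$.
The query keeps a set $\Sigma$ of \emph{opened} gates, none of which leaves $s$.
An opened gate receives its flow from the vertices of $G$, and no longer from the skeleton.

Formally, split each skeleton node $z\in Z$ into $z^-$, which keeps the incoming arcs, and $z^+$, which keeps the outgoing arcs.
The \emph{base network} has the nodes $V$ and $x^-,x^+$ for $x\in\Gamma\cup Z$.
Its arcs are:
\begin{itemize}
\item a \emph{unit arc} $x^-\to x^+$ of capacity one for each $x\in\Gamma\cup Z$;
\item the skeleton arcs, except those entering a node $b^-$ with $b\in\Sigma$;
\item an arc $\tail(b)\to b^-$ for each gate $b$ that leaves $s$ or is in $\Sigma$.
\end{itemize}
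Arcs of the last two kinds have infinite capacity.
We extend the base network in two ways.
We may add an edge of $G^\circ$, with capacity one, between its endpoints in $V$.
We may also add a \emph{jump}, which is an arc $b^+\to v$ of infinite capacity with $b\in\Gamma$ and $\head(b)\in J(v)$.
Every flow from $s$ to $t$ in an extended network has value at most $k$.

\subsubsection{Computing a flow.}
Given $\Sigma$, we start with the base network and the zero flow $f$.
A node is \emph{live} if it is reachable from $s$ in the current residual network, and \emph{dead} otherwise.
While $t$ is live we augment $f$ by one unit.
When $t$ is dead we search for arcs to add.

The \emph{key nodes} are $t$, the nodes $b^-$ with $b\in\Sigma$, and the nodes $b^+$ that send flow along a jump.
The flow on the jumps ends at $t$ or continues to opened gates, so it totals at most $k+|\Sigma|$.
Thus there are at most $2|\Sigma|+k+1$ key nodes.

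A search grows a set $W\subseteq V\setminus\{s\}$.
For each $v\in W$ it keeps, by parent pointers, a path from $v$ to a dead key node.
This path consists of residual arcs and of edges of $G^\circ$ that are not yet in the network.
At first $W$ contains $t$, the tails of the opened gates $b$ with $b^-$ dead,
and the heads of the jumps that carry flow out of a dead node.
Each $v\in W$ is processed once, as follows.
\begin{enumerate}
\item If $v$ is live, stop at $v$.
\item For each added edge $(v,u)$ of $G^\circ$ that carries flow, put $u$ in $W$.
\item Compute $\partial J(v)$. Call $v$ \emph{active} if $b^+$ is live for some $b\in\partial J(v)$.
If $v$ is active, scan the edges of $G$ that enter it.
On an edge $(u,v)$ of $G^\circ$ that is not in the network or carries no flow, put $u$ in $W$.
On a gate $b$ with $b^+$ live, add the jump $b^+\to v$ and stop at $v$.
\end{enumerate}
The search has a budget of
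\[
B=\lceil \kappa k^3m/r\rceil \text{ scanned edges, where } \kappa=k^{8g+7}.
\]
If it scans $B$ edges without stopping, it picks one of them uniformly at random.
The head $v$ of this edge is active.
The search adds a \emph{random jump} $b^+\to v$, for some $b\in\partial J(v)$ with $b^+$ live, and stops at $v$.

When a search stops at $v$, we add the missing edges on the path of $v$.
This makes a dead key node live.
If instead all of $W$ is processed, the search is \emph{exhausted} and we return $f$.
While $f$ is unchanged, the key nodes are fixed and live nodes stay live.
So the computation ends after at most $(k+1)(2|\Sigma|+k+1)$ searches.

\begin{lemma}\label{lem:lower}
The returned flow has value $|f|\ge\lambda$.
\end{lemma}
\begin{proof}
Consider the exhausted search.
Let $U$ consist of $W$ and all dead nodes outside $V$.
Then $t\in U$, $s\notin U$, and every node of $U$ is dead.

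No flow leaves $U$.
Flow from a dead node to a live node would give a residual arc in the opposite direction.
Flow from $U$ to a vertex of $V$ uses a jump or an edge of $G^\circ$,
and that vertex was put in $W$ at the start or in step~2.
Hence exactly $|f|$ units enter $U$.

Let $C\subseteq E$ consist of the edges $x$ with $x^-$ live and $x^+$ dead,
and of the added edges of $G^\circ$ that enter $W$ and carry flow.
Each of these accounts for a different saturated arc entering $U$, so $|C|\le|f|$.
It remains to show that $C$ separates $s$ from $t$ in $G$.

Suppose that a simple path from $s$ to $t$ avoids $C$.
Let $b_1,\ldots,b_q$ be its gates, and let $P_i$ be the subpath of $G^\circ$ that follows $b_i$.
The node $b_1^-$ is live.
Whenever $b_i^-$ is live so is $b_i^+$, because $b_i\notin C$.
Assume inductively that $b_1^+,\ldots,b_i^+$ are live.

We claim that the last vertex of $P_i$ is not in $W$.
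For a vertex $v$ of $P_i$, the path enters $J(v)$ on its way to $v$.
By Lemma~\ref{lem:cells}(a) it does so through one of $b_1,\ldots,b_i$.
So every vertex of $P_i$ that lies in $W$ is active.
Its predecessor on $P_i$ is then in $W$ too:
by step~3 if their edge carries no flow, and because this edge is not in $C$ otherwise.
If the last vertex were in $W$, then $\head(b_i)$ would be in $W$ and active.
The search would have stopped on scanning $b_i$, which proves the claim.

If $i<q$ and $b_{i+1}\in\Sigma$, the claim and the initial contents of $W$ show that $b_{i+1}^-$ is live.
If $i<q$ and $b_{i+1}\notin\Sigma$, Lemma~\ref{lem:skeleton}(a) gives a path in the network from $b_i^+$ to $b_{i+1}^-$.
Its unit arcs belong to edges outside $C$, so again $b_{i+1}^-$ is live.
The induction therefore reaches $i=q$, where the claim contradicts $t\in W$.
\qed
\end{proof}

\subsubsection{Opening gates.}
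Decompose $f$ into $|f|$ simple paths and discard any cycles.
Each path passes the unit arcs of some gates $b_1,\ldots,b_q$, of which only $b_1$ leaves $s$.
The part from $b_i^+$ to $b_{i+1}^-$, or from $b_q^+$ to $t$, is a \emph{link}.
A link that ends at an unopened gate lies in the skeleton.
Every other link is \emph{explicit}: it makes one jump and then follows a path of $G^\circ$ to $t$ or to the tail of an opened gate.
The paths have at most $k+|\Sigma|$ explicit links in total.

The query also keeps a set $Y$ of \emph{watched} gates.
It starts with $\Sigma=Y=\emptyset$ and runs $g$ \emph{stages} of $2k^3+1$ \emph{rounds} each.
A round does the following.
\begin{enumerate}
\item Compute a flow for the current $\Sigma$, starting again from the base network, and decompose it.
\item For each path $P$ and each $y\in Y$, consider the unopened gates $b\neq b_1$ of $P$ with $\head(y)\in J(\tail(b))$.
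If there are any, select the last one on $P$.
\item Add all selected gates to $\Sigma$.
\end{enumerate}
At the end of a stage we add to $Y$ every gate at which an explicit link of that stage starts.
The answer is the least flow value found in any round.

\begin{lemma}\label{lem:upper}
If $(s,t)$ is typical and no random jump ends at a bad vertex, then the answer is at most $\lambda+\lfloor\lambda/g\rfloor$.
\end{lemma}
\begin{proof}
Let $T^*$ be the cut of Lemma~\ref{lem:star}.
If $b^+\to w$ is an added jump and $\head(b)\notin T^*$, then $w\notin T^*$.
This is clear when $w=\head(b)$.
Otherwise the jump is random and $w$ is not bad, so $w\in T^*$ would give $\head(b)\in J(w)\subseteq T^*$.

Say that a round \emph{exposes} an edge $c\in\partial T^*$ if $c$ lies on an explicit link
that starts at a gate whose head is outside $T^*$.
Since $|\partial T^*|=\lambda$, there is a stage in which at most $\lfloor\lambda/g\rfloor$ edges are exposed for the first time.
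Call an edge \emph{old} if it was exposed before this stage.
A gate is selected in at most one round, and at most $2k^3$ gates have a bad tail.
So some round of this stage selects no gate with a bad tail.
We bound the flow value of that round.

The \emph{checkpoints} of a path are
\[
s=\tail(b_1),\ \head(b_1),\ \tail(b_2),\ \ldots,\ \head(b_q),\ t .
\]
The \emph{entry} of the path is the gate or link that follows its last checkpoint outside $T^*$.
We find one edge of $\partial T^*$ for each path, according to the type of its entry.
\begin{enumerate}
\item[(i)] The entry is a gate. We take this gate.
\item[(ii)] The entry is an explicit link. Its jump lands outside $T^*$ and its path in $G^\circ$ ends inside.
We take an edge of $\partial T^*$ on this path. The edge is exposed by the round.
\item[(iii)] The entry is a skeleton link. All entries of this type are node-disjoint.
Lemma~\ref{lem:skeleton}(b), applied to their endpoints, gives equally many edge-disjoint trails in $G^\circ$.
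Each trail starts outside $T^*$ and ends inside, and we take an edge of $\partial T^*$ from each.
\end{enumerate}
Edges of the same type are distinct.
Edges of type (i) are gates and the others are not.

We claim that no edge $c$ of type (iii) is old.
Suppose otherwise.
Then in an earlier stage $c$ was on an explicit link that began with a jump $y^+\to w$, where $\head(y)\notin T^*$.
So $y\in Y$.
The trail that contains $c$ ends at $\tail(b)$, where $b$ is the unopened gate that ends the entry of some path $P$.
Following the earlier link up to $c$, and then the trail, we see that $w$ reaches $\tail(b)$ in $G^\circ$.
By Lemma~\ref{lem:cells}(b) and (c),
\[
\head(y)\in J(w)\subseteq J(\tail(b)).
\]
Hence for $P$ and $y$ the round selects a gate $b'$, which is $b$ or comes later on $P$.
Its tail is a checkpoint after the entry, so $\tail(b')\in T^*$.
But the cell of $\tail(b')$ contains $\head(y)\notin T^*$.
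By Lemma~\ref{lem:star}, $\tail(b')$ is bad, contrary to the choice of the round.

Thus the edges of types (i) and (iii) and the old edges of type (ii) are all distinct, and there are at most $\lambda$ of them.
The other edges of type (ii) are first exposed in this stage, so there are at most $\lfloor\lambda/g\rfloor$ of them.
\qed
\end{proof}

\begin{theorem}\label{thm:query}
On every small pair the query takes $O(m/k)$ time.
On a typical pair its answer lies in $[\lambda,\lambda+\lfloor\lambda/g\rfloor]$ with probability at least $1-1/k$.
\end{theorem}
\begin{proof}
We first count the searches.
Let $a=k+|\Sigma|+|Y|$ at the start of a stage.
The stage has at most $3k^3$ rounds, and each opens at most $k|Y|$ gates.
So $k+|\Sigma|\le4k^4a$ throughout the stage, and at most $12k^7a$ gates are added to $Y$.
Thus a stage multiplies $a$ by at most $17k^7\le k^8$, and $a$ never exceeds $k^{8g+1}$.
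A round then makes at most $2(k+1)k^{8g+1}\le k^{8g+3}$ searches.
There are at most $3gk^3\le k^4$ rounds, so there are at most $\kappa$ searches.

A search scans each edge at most once.
On a typical pair, whatever happened before, a random jump ends at a bad vertex with probability at most
\[
\frac{k^2m/r}{B}\le\frac1{\kappa k}.
\]
The union bound and Lemmas~\ref{lem:lower} and~\ref{lem:upper} give the second statement.

Each search adds at most $B+1$ arcs, so the network always has $O(\kappa B)+r^{O(1)}$ arcs.
Isolated vertices are not represented.
The same bound holds for the number of vertices that a search processes,
and each of them costs $\tilde O(k^{2.5}\sqrt r)$ time by Lemma~\ref{lem:boundary}.
This dominates the scanning and the time to find live nodes, to augment and to decompose.
Selecting gates takes $r^{O(1)}$ time.
The total is
\begin{align*}
\tilde O\bigl(\kappa^2Bk^{2.5}\sqrt r+r^{O(1)}\bigr)
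&=\tilde O\bigl(\kappa^3k^{5.5}m/\sqrt r+r^{O(1)}\bigr)\\
&=\tilde O\bigl(mk^{26.5-31g}+m^{1/4}\bigr)=O(m/k).
\end{align*}
\qed
\end{proof}

Finally we remove the errors.
During preprocessing we draw and store $\kappa$ independent uniform numbers in $\{1,\ldots,B\}$.
The $j$th search of every query uses the $j$th number for its random choice.
We run the query on all small pairs and compare each answer with $\lambda(s,t)$.
Pairs whose answer is outside the allowed range are stored, with their exact values, in a static hash table \cite{FKS84}.
A query looks in this table first.

The skeletons and the structure of Lemma~\ref{lem:boundary} are correct with high probability.
When they are, Lemma~\ref{lem:typical} and Theorem~\ref{thm:query} bound the expected size of the table by $O(n^2/k)$.
We restart the preprocessing if the table exceeds twice this bound or if some query exceeds its time bound.
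Each attempt takes polynomial time and succeeds with constant probability.
With Theorem~\ref{thm:space} this gives our main result.

\begin{corollary}\label{cor:main}
There is an absolute constant $c_0>0$ such that, for every fixed $g\ge1$,
the max-flow oracle problem has a solution with $O(m^{2-c_0/g})$ space and $O(m^{1-c_0/g})$ worst case query time.
The oracle is built in expected polynomial time and is correct on every pair.
Taking $g=\lceil1/\varepsilon\rceil$ gives a $(1+\varepsilon)$-approximation.
\end{corollary}

\section{Cell Boundary Query Solution}\label{sec:boundary}
In this section we prove Lemma~\ref{lem:boundary}.
We first show how to store many inner products.
Then we express membership in a landmark cut as an inner product,
and finally we find $\partial J(v)$ with few such tests.

\subsection{Inner Products}
The construction in the next lemma is that of Alman and Vassilevska Williams \cite{AVW26},
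which is built on an identity of Sch\"onhage \cite{Sch81}.
We need parameters for which the saving in space exceeds the dimension, so we include a proof.

\begin{lemma}\label{lem:inner}
Given $N_1$ row vectors and $N_2$ column vectors of dimension $D\ge2$ over a field,
we can build in polynomial time a structure of
\[
O\bigl(N_1N_2/D^3+(N_1+N_2)D^{O(1)}\bigr)
\]
words and field elements that returns the inner product of any row and column in $O(\sqrt D)$ operations.
\end{lemma}
\begin{proof}
Let $\Omega=\{1,2,3\}^2\cup\{\infty\}$.
Put $\mu(\infty)=-1$, and $\mu=1$ on the nine finite symbols.
Define functions on $\Omega$ by
\begin{align*}
u_i(a,b)&=[a=i], & p_{ij}(a,b)&=([a=i]-[a=3])\,[b=j],\\
w_j(a,b)&=[b=j], & q_{ij}(a,b)&=[a=i]\,([b=j]-[b=3]).
\end{align*}
The indices of $u,w$ are in $\{1,2,3\}$ and those of $p,q$ are in $\{1,2\}$.
At $\infty$ the functions $u_i,w_j$ are $1$ and the functions $p_{ij},q_{ij}$ are $0$.
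For the pairing $(\phi,\psi)=\sum_{\Omega}\mu\phi\psi$, direct summation gives
\begin{equation}\label{eq:pairing}
(u_i,w_j)=(u_i,q_{i'j'})=(p_{ij},w_{j'})=0,\qquad (p_{ij},q_{i'j'})=[i=i'][j=j'].
\end{equation}

Let $d=\lceil(\log_4D)/10\rceil$, $h=10d$ and $L=(9\cdot4^{40}+1)h$.
Pad the vectors to dimension $4^h=O(D)$ and index their coordinates by $\tau\in(\{1,2\}^2)^h$.
Let $\nu=\lfloor\binom Lh^{1/2}\rfloor$, and fix distinct $h$-subsets $S_{\alpha\beta}$ of $\{1,\ldots,L\}$ for $1\le\alpha,\beta\le\nu$.
Split the rows into groups of $\nu3^{L-h}=D^{O(1)}$ vectors, padding with zero vectors, and do the same for the columns.
Inside a group, write the rows as $x_{\alpha,\rho}$ and the columns as $y_{\beta,\sigma}$,
where $\rho,\sigma\in\{1,2,3\}^{L-h}$.

For each row group we store a function $F$ on $\Omega^L$, and for each column group a function $F'$:
\begin{align*}
F(\omega)&=\sum_{\alpha,\beta,\rho,\tau}x_{\alpha,\rho}[\tau]
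 \prod_{i\in S_{\alpha\beta}}p_{\tau_i}(\omega_i)\prod_{i\notin S_{\alpha\beta}}u_{\rho_i}(\omega_i),\\
F'(\omega)&=\sum_{\alpha,\beta,\sigma,\tau}y_{\beta,\sigma}[\tau]
 \prod_{i\in S_{\alpha\beta}}q_{\tau_i}(\omega_i)\prod_{i\notin S_{\alpha\beta}}w_{\sigma_i}(\omega_i).
\end{align*}
Here the entries of $\tau$ are assigned in order to the positions in $S_{\alpha\beta}$, and those of $\rho,\sigma$ to the other positions.
Each function takes $10^L=D^{O(1)}$ space.

Let $\Phi(\omega)=F(\omega)F'(\omega)\prod_i\mu(\omega_i)$ and $S=S_{\alpha\beta}$.
We claim that
\begin{equation}\label{eq:sum}
\langle x_{\alpha,\rho},y_{\beta,\sigma}\rangle=
\sum_{\omega:\ \omega_i=(\rho_i,\sigma_i)\text{ for all }i\notin S}\Phi(\omega).
\end{equation}
Take a term of $F$ with set $S'$ and a term of $F'$ with set $S''$.
Their contribution is a product over the positions.
By (\ref{eq:pairing}) it vanishes unless $S\subseteq S'\cap S''$, that is, unless $S'=S''=S$.
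In that case the positions outside $S$ force the indices $\rho$ and $\sigma$,
and the positions in $S$ force the two terms to have the same $\tau$.
This proves (\ref{eq:sum}).

A \emph{pattern} is a word in $(\Omega\cup\{*\})^L$ with exactly $h-d$ symbols from $\{\infty,*\}$,
in which every $\infty$ precedes every $*$.
For each pair of groups and each pattern, we store the sum of $\Phi$ over the words that match it, where $*$ matches any symbol.
One table of size $11^L$ gives the addresses of the patterns.
The number of stored sums per pair of vectors is
\[
\frac{(h-d+1)\binom L{h-d}9^{L-h+d}}{\nu^2\,9^{L-h}}
\le4(h+1)\Bigl(\frac{9h}{L-h}\Bigr)^{d}
=4(h+1)4^{-4h}=O(D^{-3}).
\]
This gives the space bound.

To evaluate (\ref{eq:sum}), we compute $\Phi(\omega)$ from $F$ and $F'$ for the words with fewer than $d$ finite symbols in $S$.
We classify the other words by the positions and values of their first $d$ finite symbols in $S$.
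Each class is the set of words that match one pattern, so its sum is stored.
The number of terms is
\[
\sum_{j\le d}\binom hj9^j\le(9eh/d)^d\le4^{4d}=O(D^{0.4}),
\]
and each is found in $O(\log D)$ time.
\qed
\end{proof}

\subsection{Membership in a Landmark Cut}
Let $\F$ be a prime field of size $\Theta(m^{10})$.

\begin{lemma}\label{lem:subspace}
In polynomial time we can find subspaces $U_\ell(v)\subseteq\F^{k+1}$, for $\ell\in\Lambda$ and $v\in V$,
such that with high probability, for all $\ell$ and all $s\ne v$,
\[
v\in T(s,\ell)\iff U_\ell(v)\not\subseteq U_\ell(s).
\]
\end{lemma}
\begin{proof}
Let $M$ be the matrix indexed by $E\times E$ whose entry $(e,e')$ is a separate variable if $\head(e)=\tail(e')$, and zero otherwise.
Let $E_1,E_2\subseteq E$ have equal size.
By Jacobi's identity, the $(E_1,E_2)$ minor of $(I-M)^{-1}$ is nonzero exactly when
the $(E\setminus E_2,E\setminus E_1)$ minor of $I-M$ is nonzero.
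The terms of the latter have distinct monomials.
They correspond to systems of edge-disjoint trails that link $E_1$ to $E_2$, together with disjoint closed trails.
Hence the rank of any submatrix of $(I-M)^{-1}$ is the maximum number of edge-disjoint trails from its rows to its columns.
We substitute random elements of $\F$ for the variables.
The minors of $I-M$ have degree at most $m$, so with high probability this preserves the $O(n^2r)$ ranks used below.

For $v\ne\ell$, take the submatrix whose rows are the edges leaving $v$ and whose columns are the at most $k$ edges entering $\ell$.
Let $U_\ell(v)$ be its row space, padded with zero coordinates.
Put $U_\ell(\ell)=\F^{k+1}$.
The claim is clear if $s=\ell$ or $v=\ell$.
Otherwise $\dim U_\ell(s)=\lambda(s,\ell)$,
and $\dim(U_\ell(s)+U_\ell(v))$ is the least $\delta(X)$ of an $(s,\ell)$-cut $X$ that avoids $v$.
The second number is larger exactly when every minimum cut contains $v$.
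\qed
\end{proof}

Choose independent uniform vectors $y_{v,\ell}\in U_\ell(v)$ and $x_{s,\ell}\in U_\ell(s)^\perp$.
For a set $A$ of landmarks, the sum $\sum_{\ell\in A}\langle x_{s,\ell},y_{v,\ell}\rangle$
is a polynomial of degree at most two in the random coefficients.
It is the zero polynomial exactly when no $\ell\in A$ has $v\in T(s,\ell)$.
Otherwise its value is nonzero with probability at least $1-2/|\F|$.

Put the landmarks in a new uniformly random order, and let $T_1,T_2,\ldots$ be the landmark cuts of $s$ in this order.
Build a balanced binary tree whose leaves are the ordered landmarks.
We make a column for each vertex $v$ by concatenating its vectors $y_{v,\ell}$.
We make a row for each small source $s$, each head $u$ of a gate of $s$, and each node of the tree.
Block $\ell$ of this row is $x_{s,\ell}$ if $\ell$ lies below the node and $u\notin T(s,\ell)$, and is zero otherwise.

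There are $O(nkr^2)$ rows and $n$ columns, which we pad to dimension $D=r(k+1)$.
Lemma~\ref{lem:inner} stores them in
\[
O(n^2kr^2/D^3)+n\cdot r^{O(1)}=O(m^2/k)
\]
space.
We also store the lists $\partial T_j$ of each small source.
With high probability, every inner product correctly tells whether some landmark cut below its node contains $v$ and misses $u$.
By walking down the tree we can therefore find
\[
\varphi(u)=\min\{j:\ v\in T_j,\ u\notin T_j\}
\]
in $\tilde O(\sqrt{rk})$ time, where the minimum of the empty set is $\infty$.

\subsection{Finding the Boundary}
Fix $s$ and $v$.
For a family $\mathcal F$ of landmark cuts that contain $v$, let $J_{\mathcal F}$ be their intersection with $V\setminus\{s\}$.
By Lemma~\ref{lem:uncross}, $\delta(J_{\mathcal F})\le k$.
Moreover, for $\mathcal F\subseteq\mathcal F'$,
\begin{equation}\label{eq:same}
\partial J_{\mathcal F'}=\partial J_{\mathcal F}\iff
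\text{all heads of edges of $\partial J_{\mathcal F}$ lie in $J_{\mathcal F'}$}.
\end{equation}
Indeed, the right side says that $\partial J_{\mathcal F}\subseteq\partial J_{\mathcal F'}$,
and Lemma~\ref{lem:uncross} gives $\delta(J_{\mathcal F'})\le\delta(J_{\mathcal F})$.

Let $J_i$ be the set $J_{\mathcal F}$ for the family of those cuts among $T_1,\ldots,T_i$ that contain $v$.
The head $u$ of a gate is in $J_i$ exactly when $\varphi(u)>i$.
We start from $\partial J_0$, the set of edges leaving $s$.
Given $\partial J_i$, let $j$ be the least value of $\varphi$ on its heads.
If $j=\infty$, then $\partial J(v)=\partial J_i$ by (\ref{eq:same}).
Otherwise the boundary next changes at step $j$.
The new boundary $\partial J_j$ consists of the edges of $\partial J_i\cup\partial T_j$ whose head $u$ has $\varphi(u)>j$.
So each change costs $O(k)$ evaluations of $\varphi$.

\begin{lemma}\label{lem:changes}
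With high probability, for all $s$ and $v$ the boundary changes $O(k\log m)$ times.
\end{lemma}
\begin{proof}
Call $T\in\mathcal F$ \emph{extreme} if $\partial J_{\mathcal F-T}\ne\partial J_{\mathcal F}$.
We first show that at most $4k$ members are extreme.
By (\ref{eq:same}), an extreme $T$ has an edge $e_T\in\partial J_{\mathcal F-T}$ whose head lies in every member except $T$.
These edges are therefore distinct.
The tail of $e_T$ is $s$ or lies outside another member $T'$.
Form $\mathcal R$ by keeping each member of $\mathcal F$ independently with probability $1/2$.
The edge $e_T$ enters $J_{\mathcal R}$ whenever $T$ is dropped and $T'$, if it is needed, is kept.
This has probability at least $1/4$.
Since $\delta(J_{\mathcal R})\le k$ always, there are at most $4k$ extreme members.

Now use backwards analysis \cite{Sei93}, revealing the order from its end.
Given the landmarks after position $j$, the landmark at position $j$ is uniform among the remaining ones.
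The boundary changes at step $j$ only if its cut is extreme among the remaining cuts that contain $v$.
This has probability at most $4k/j$.
So the number $X$ of changes satisfies
\[
\mathrm E[2^X]\le\prod_{j\le r}(1+4k/j)\le(er)^{4k}.
\]
By Markov's inequality, $X\le4k\log_2(er)+5\log_2m$ with probability at least $1-m^{-5}$.
Take a union bound over $s$ and $v$.
\qed
\end{proof}

A boundary query thus makes $\tilde O(k^2)$ evaluations of $\varphi$ and takes $\tilde O(k^{2.5}\sqrt r)$ time.
This completes the proof of Lemma~\ref{lem:boundary}.

\section{Bounded Connectivity Query and Vertex Connectivity Query}\label{sec:related}
Often one only needs to know whether a pair survives a few failures.
It may also be the vertices that fail.

\begin{definition}
For a fixed integer $c$, a \emph{bounded connectivity query} asks for the exact value of $\min(\lambda(s,t),c)$.
A \emph{vertex connectivity query} asks for the maximum number of internally vertex-disjoint paths from $s$ to $t$.
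\end{definition}

For bounded connectivity, use Corollary~\ref{cor:main} with $g=c$.
If $\lambda<c$ then $\lfloor\lambda/g\rfloor=0$ and the oracle returns $\lambda$.
Otherwise it returns at least $c$.
If all out-degrees are at most $\Delta$, then $c=\Delta+1$ gives every value exactly.

For vertex connectivity, replace each vertex $v$ by an edge from $v_{\mathrm{in}}$ to $v_{\mathrm{out}}$,
and each edge $(u,v)$ by $(u_{\mathrm{out}},v_{\mathrm{in}})$.
The new graph has $O(m)$ edges and the required value is $\lambda(s_{\mathrm{out}},t_{\mathrm{in}})$.

\begin{corollary}
Corollary~\ref{cor:main} also holds for vertex connectivity.
Edge and vertex connectivity up to a fixed bound $c$ can be reported exactly
with $O(m^{2-c_0/c})$ space and $O(m^{1-c_0/c})$ query time.
In particular, directed graphs of bounded degree have exact edge and vertex connectivity oracles
with $n^{2-\Omega(1)}$ space and $n^{1-\Omega(1)}$ query time.
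\end{corollary}

\section{Conclusions}\label{sec:conclusions}
We have shown that sparse directed graphs with unit capacities have $(1+\varepsilon)$-approximate max-flow oracles
with truly subquadratic space and truly sublinear query time.
The oracles are exact for bounded flow values, and they extend to vertex connectivity.

We do not obtain exact answers for unbounded flow values.
Our analysis would need $\lambda+1$ stages, and each stage may multiply the number of opened gates by a power of $k$.
Integer capacities can be replaced by parallel edges, but then $m$ is the total capacity, so large capacities remain open as well.
It would also be interesting to get a substantially larger exponent $\gamma$.

\end{document}
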